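\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\un}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}\ }
\DeclareMathOperator{\dv}{div}

\title[Spherical galactic models of infinite energy]{Orbital stability of spherical galactic models\\ of infinite mass and energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
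Lemou, M\'ehats and Rapha\"el proved the orbital stability of the compactly supported steady states of the gravitational Vlasov-Poisson system which decrease with the particle energy. We show that orbital stability under general perturbations requires no assumption at spatial infinity. The mass and the energy may both be infinite, as they are for the regular and singular isothermal spheres and for the polytropes of index larger than five. Global weak solutions are constructed near all these states. For bounded models of infinite energy which satisfy a growth condition and a Hardy condition, the relative entropy stays below a constant multiple of its initial value. This covers the isothermal sphere, whose center drifts at most like $\sqrt t$. An explicit example shows that the Hardy condition cannot be dropped.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The gravitational Vlasov-Poisson system}

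A collisionless galaxy is described by a density $f(t,x,v)\ge0$ on $\RR^3\times\RR^3$ which solves
\begin{equation}\label{vp}
\pa_tf+v\cdot\na_xf-\na\phi_f\cdot\na_vf=0,\qquad \Delta\phi_f=\rho_f=\int_{\RR^3}f\,dv .
\end{equation}
Smooth decaying solutions conserve the Hamiltonian and the volumes of the level sets,
$$\cH(f)=\frac12\int_{\RR^6}|v|^2f-\frac12\int_{\RR^3}|\na\phi_f|^2,\qquad \mu_f(s)=|\{f>s\}|,\quad s>0 .$$

By a \emph{nonincreasing spherical model} we mean a nonzero function
$$Q(x,v)=F(e),\qquad e=\frac{|v|^2}2+\Phi(r),\qquad r=|x|,$$
where $F:\RR\to[0,+\infty]$ is nonincreasing and, for some $\alpha\in[0,5/2)$,
\begin{equation}\label{model}
r^2\Phi'(r)=m(r):=\int_0^r\rho_Q(\tau)\tau^2d\tau,\qquad \rho_Q(r)=O(r^{-\alpha})\ \text{ as }r\to0 .
\end{equation}
The exponent $5/2$ is the one at which a central cusp acquires infinite energy. Nothing is assumed as $r\to\infty$, and $F$ may have jumps and flat parts. We normalize\footnote{If $\Phi(0)$ is finite, the values of $F$ below $\Phi(0)$ do not affect $Q$. If $\Phi(0)=-\infty$, then $Q$ is unbounded. Indeed \eqref{model} gives $|\Phi|\lesssim r^{-1/2}$ near $0$, so a bounded $Q$ has $\rho_Q\lesssim1+|\Phi|^{3/2}\lesssim r^{-3/4}$ there, and then $\Phi$ and $\rho_Q$ are bounded near $0$.} $F$ by $F(-\infty)=+\infty$.

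The following classical models satisfy $\Phi'(r)\simeq r^{-\gamma}$ for $r\ge1$ with $\gamma<3/2$, so that their mass and their energy are infinite.
\begin{itemize}
\item[--] The \emph{isothermal sphere} $F(e)=\exp(-e)$, for which $\gamma=1$. The same $F$ gives the singular isothermal sphere $\rho_Q=2/r^2$, the standard model for a flat rotation curve.
\item[--] The \emph{polytropes} $F(e)=(e_0-e)_+^p$ with $p>7/2$, for which $\gamma=1+\frac4{2p+1}$.
\item[--] The \emph{Lorentzian models} $F(e)=(1+e)_+^{-\kappa}$, $\Phi(0)=0$, with $\kappa>3/2$, for which $\gamma=1-\frac4{2\kappa-1}$.
\end{itemize}
For the first two we refer to \cite{BT,Ch}. For the third, $\rho_Q=c(1+\Phi)^{3/2-\kappa}$, and \eqref{doubling} below gives $r^2\rho_Q\le3r\Phi'\le8(1+\Phi)$. Hence $1+\Phi\gtrsim r^{1-\gamma}$, and the remaining bounds follow by integrating \eqref{model}.

Near such states $\cH$ has no meaning, and we replace it by a relative functional. Let
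\begin{equation}\label{defD}
E(s)=\sup\{e\in\RR:\ F(e)>s\},\qquad D(f)=\int_{\RR^6}\int_{Q(x,v)}^{f(x,v)}\big(e-E(s)\big)\,ds\,dxdv .
\end{equation}
The inner integral is nonnegative. For the isothermal sphere, $D$ is Boltzmann's relative entropy $\int f\log(f/Q)-f+Q$. Our energy space is
$$\cE_Q=\big\{f\ge0:\ D(f)<\infty,\ \rho_f\in L^1_{loc},\ \rho_f-\rho_Q=\Delta h_f\ \text{ for some }h_f\in\dot H^1(\RR^3)\big\},$$
and on it we set
$$\phi_f=\Phi+h_f,\qquad \cH_Q(f)=D(f)-\frac12\|\na h_f\|_{L^2}^2 .$$
Let $\mathcal B$ be the set of bounded continuous functions on $\RR_+$ which vanish near $0$. A \emph{weak solution} with datum $f_0$ is a map $f:[0,\infty)\to\cE_Q$, $f(0)=f_0$, with the following properties. For each $\beta\in\mathcal B$, the function $\beta(f)$ is weakly continuous in time and solves the transport equation in \eqref{vp} in the sense of distributions. Moreover
\begin{equation}\label{conserv}
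h_f\in\mathcal C([0,\infty),\dot H^1),\qquad \mu_{f(t)}=\mu_{f_0},\qquad \cH_Q(f(t))\le\cH_Q(f_0).
\end{equation}
If $f_0$ is bounded, then $f$ itself is a distributional solution.

\subsection{Previous results}

The linear stability of decreasing spherical models goes back to Antonov \cite{A} and to Doremus, Feix and Baumann \cite{DFB}; see \cite{BT}. Nonlinear stability was first obtained for minimizers of energy-Casimir functionals. This theory reaches the polytropes up to the Plummer exponent $p=7/2$; see Guo and Rein \cite{GR} and the survey \cite{R}. The general compactly supported case was settled by means of rearrangements with respect to the particle energy, an idea which comes from the physics literature \cite{Ga,Al}.

\begin{theorem}[Lemou, M\'ehats and Rapha\"el \cite{LMR}]\label{thmLMR}
Let $Q=F(e)\ne0$ be a continuous compactly supported steady state, with $\Phi(\infty)=0$. Assume that $F$ is continuous, vanishes on $[e_0,\infty)$ for some $e_0<0$, and is $\mathcal C^1$ with $F'<0$ on $(-\infty,e_0)$. Given $M,\eps>0$, there is $\eta>0$ such that every weak solution with
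$$\|f_0-Q\|_{L^1}\le\eta,\qquad \cH(f_0)\le\cH(Q)+\eta,\qquad \|f_0\|_{L^\infty}\le\|Q\|_{L^\infty}+M$$
satisfies $\inf_z\|(1+|v|^2)(f(t,x+z,v)-Q(x,v))\|_{L^1}\le\eps$ for all $t\ge0$.
\end{theorem}

Lemou \cite{L} later made this result quantitative for the same class of models. All these arguments start from a finite Hamiltonian. Isothermal spheres and polytropes with $p>7/2$ are usually confined to a box, where the entropy criterion yields stability only below a critical density contrast \cite{LW,Cha}. The Cauchy problem with infinite mass has been studied in other settings \cite{J,CM}. We do not know of an earlier nonlinear stability theorem for an isolated galaxy of infinite energy.

\subsection{Statement of the results}

We write $f^z(x,v)=f(x+z,v)$. The first theorem applies to every model.

\begin{theorem}[Orbital stability without conditions at infinity]\label{thm1}
Let $Q$ be a nonincreasing spherical model. For every $\eps>0$ there is $\eta>0$ with the following property. If $f_0\in\cE_Q$ and
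\begin{equation}\label{hyp1}
\|f_0-Q\|_{L^1}+\|f_0-Q\|_{L^{9/7}}\le\eta,\qquad \cH_Q(f_0)\le\eta,
\end{equation}
then a weak solution with datum $f_0$ exists, and for every such solution there are shifts $z(t)\in\RR^3$ with
\begin{equation}\label{concl1}
\int_{\RR^6}(1+|v|^2)\big(|f^{z(t)}(t)-Q|-\eps\big)_+\,dxdv\le\eps\qquad\text{for all }t\ge0 .
\end{equation}
\end{theorem}

The second theorem controls the whole of phase space, with a linear bound, and it allows perturbations of infinite mass. It involves the following conditions, to be satisfied for all $r\ge1$:
$$\mathrm{(G)}\ \ m(r)\gtrsim\sqrt r,\qquad \mathrm{(A)}\ \int_r^\infty\Phi'(\tau)^2d\tau\lesssim r\Phi'(r)^2,\qquad \mathrm{(B)}\ \int_0^r\Phi'(\tau)^2d\tau\lesssim r\Phi'(r)^2 .$$
When $\Phi'\simeq r^{-\gamma}$, they mean $\gamma\le3/2$, $\gamma>1/2$ and $\gamma<1/2$ respectively.

\begin{theorem}[Stability in relative entropy]\label{thm2}
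Let $Q$ be a bounded nonincreasing spherical model which satisfies {\rm(G)} and one of {\rm(A)}, {\rm(B)}. Let $M\ge\|Q\|_{L^\infty}$. There are $\eta_0,C>0$ with the following property. If $0\le f_0\le M$ and $D(f_0)\le\eta_0$, then $f_0\in\cE_Q$, a weak solution with datum $f_0$ exists, and every such solution satisfies
\begin{equation}\label{concl2}
D\big(f^{z(t)}(t)\big)\le C\,D(f_0)\qquad\text{for all }t\ge0 .
\end{equation}
Here $z(t)=0$ in case {\rm(B)}. In case {\rm(A)}, for every $R\ge1$,
\begin{equation}\label{drift}
|z(t)|\le C\sqrt{D(f_0)}\ \frac{R^{3/2}}{m(R)}\qquad\text{for }\ 0\le t\le t_R:=\Big(\frac{R^3}{m(R)}\Big)^{1/2}.
\end{equation}
\end{theorem}

This covers all the bounded examples above except one, and the exception is real.

\begin{proposition}[The exceptional model]\label{propfail}
For the Lorentzian model with $\kappa=9/2$ and $M=2$, there are no constants $\eta_0,C$ for which \eqref{concl2} holds, whatever the choice of $z(t)$.
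\end{proposition}

\noindent{\it Comments on the results.}

\medskip\noindent{\it 1. The isothermal sphere.} Here $m(R)\simeq R$ for $R\ge1$, and Theorem \ref{thm2} reads
$$\int_{\RR^6}\Big(f^{z(t)}\log\frac{f^{z(t)}}Q-f^{z(t)}+Q\Big)\le CD(f_0),\qquad |z(t)|^2\le CD(f_0)(1+t).$$
By contrast, a galaxy of finite mass drifts linearly after a small Galilean boost.

\medskip\noindent{\it 2. Compactly supported models.} Theorem \ref{thm1} contains Theorem \ref{thmLMR}. Take $F=+\infty$ below $\Phi(0)$. Then $E$ is bounded and
$$\cH_Q(f)=\cH(f)-\cH(Q)-\int_0^\infty E(s)(\mu_f-\mu_Q)\,ds,$$
so the hypotheses of Theorem \ref{thmLMR} imply \eqref{hyp1}. The solutions used in \cite{LMR} satisfy \eqref{conserv}. Since mass is conserved, \eqref{concl1} makes $f^z-Q$ small in $L^1$. By \eqref{interp} below, the kinetic energy is bounded and the potential energies are close. The energy inequality then makes $|v|^2(f^z-Q)$ small in $L^1$.

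\medskip\noindent{\it 3. What is not proved.} Theorem \ref{thm1} comes with no rate, and Theorem \ref{thm2} does not treat cusps. We do not claim that (A) or (B) is necessary for every model, nor that weak solutions are unique.

\subsection{Strategy of the proof}

As in \cite{LMR}, we bound the energy from below by a functional $\cJ$ of the potential. We do this separately for each level set $\{f>s\}$, which has finite volume even when the mass is infinite. In \cite{LMR} the Hessian of $\cJ$ is a compact perturbation of the Laplacian. Here its potential may decay only like $r^{-2}$, and this compactness is lost. We replace it by a nonlinear Antonov inequality for radial potentials whose constant does not depend on the model. Its proof uses monotone radial transport, in the spirit of the work of Calvez, Carrillo and Hoffmann \cite{CCH} on aggregation equations.

Theorem \ref{thm1} then follows by symmetrizing the potential and applying a compactness theorem of Burchard and Guo \cite{BG}. For Theorem \ref{thm2} we prove a spectral gap by a weighted Hardy inequality, and we bound the Taylor remainder by the Hardy and Sobolev inequalities.

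Section 2 contains the reduction to $\cJ$, and Section 3 its coercivity. Section 4 treats minimizing sequences. The three results are proved in Section 5, apart from the existence of solutions, which is established in the Appendix.

\section{Reduction to a functional of the gravitational potential}

We write $\|\cdot\|$ for the norm of $L^2(\RR^3)$, and $B_R$ for the ball $\{|x|<R\}$. Constants may depend on $Q$ and, where it occurs, on $M$.

\subsection{Bounds satisfied by all models}

Let
$$P(y)=\int_{\RR^3}\Big(y-\frac{|v|^2}2\Big)_+dv=\frac{16\sqrt2\,\pi}{15}\,y_+^{5/2},\qquad y_s(x)=E(s)-\Phi(x).$$
Up to a null set $\{Q>s\}=\{e<E(s)\}$. Therefore
$$\mu_Q(s)=\int_{\RR^3}P'(y_s)\,dx,\qquad \rho_Q=\int_0^\infty P'(y_s)\,ds .$$
We also set $V=\int_0^\infty P''(y_s)\,ds$ and $w(r)=m(r)/r$.

\begin{lemma}[Universal bounds]\label{lemQ}
The function $m$ is positive and nondecreasing, and $m(r)/r^3$ is nonincreasing. For $0<\tau<r$,
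\begin{gather}
\Phi(r)-\Phi(\tfrac r2)\ge\tfrac38w(r),\qquad \Phi(2r)-\Phi(r)\ge\tfrac12w(r),\qquad \Phi(r)-\Phi(\tau)\le\frac{m(r)}\tau,\label{doubling}\\
F(\Phi(r))\le Cr^{-2}w(r)^{-1/2},\qquad V(r)\le64\,r^{-2}.\label{univ}
\end{gather}
Moreover $E(\sigma)<\Phi(\infty)$ and $(Q-\sigma)_+\in L^1\cap L^{9/7}$ for every $\sigma>0$.
\end{lemma}

When $\mu_Q(s)>0$ we may thus define $r_s\in(0,\infty)$ by $\Phi(r_s)=E(s)$. Otherwise we set $r_s=0$.

\begin{proof}
Since $\Phi$ is nondecreasing, $\rho_Q$ is nonincreasing. This gives the properties of $m$, and \eqref{doubling} follows by integrating $\Phi'=m/r^2$. Next,
$$\frac{24\,w(r)}{r^2}\ge\rho_Q(r/2)\ge\int_0^\infty P'\big(y_s(r)+\tfrac38w(r)\big)ds .$$
The last integral is at least $F(\Phi(r))P'(\frac38w)$. By convexity of $P'$ it is also at least $\frac38wV$. This proves \eqref{univ}. In particular $F(\Phi(r))\le Cr^{-3/2}m(r)^{-1/2}\to0$ at infinity, so $E(\sigma)<\Phi(\infty)$.

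Finally let $s\ge\sigma$ and $r=r_s>0$, so that $r\le r_\sigma$. By \eqref{doubling} and \eqref{univ}, $\mu_Q(s)\le Cr^3w^{3/2}$ and $s\le Cr^{-2}w^{-1/2}$. Also $w\le C_\sigma r^{2-\alpha}$. For $0<p<3$ we get $s^p\mu_Q(s)\le C_\sigma r^{3-2p+(2-\alpha)(3-p)/2}$. Since $\alpha<5/2$, the exponent is positive for some $p>9/7$.
\end{proof}

\subsection{Duality on each level set}

For $A\subset\RR^3$ and $y\in\RR$, let
$$d(A,y)=\int_{\RR^3}\Big|\frac{|v|^2}2-y\Big|\,\big|\un_A-\un_{\{|v|^2<2y\}}\big|\,dv=\int_A\Big(\frac{|v|^2}2-y\Big)dv+P(y),$$
and let $B(y,b)=P(y+b)-P(y)-P'(y)b\ge0$. Since $P''$ is a multiple of $y_+^{1/2}$,
\begin{equation}\label{Bbound}
B(y,b)\le\tfrac12P''(y)b^2+Cb_+^{5/2}\un_{\{y+b>0\}}\le C\big(P'(y)|b|+|b|^{5/2}\big).
\end{equation}
If $d(A,y)<\infty$, then for $b\in\RR$ and $\xi\in\RR^3$,
\begin{gather}
d(A,y+b)=d(A,y)-b\big(|A|-P'(y)\big)+B(y,b),\label{shift}\\
b\big(|A|-P'(y)\big)+\xi\cdot\int_Av\,dv\le d(A,y)+\tfrac12P'(y)|\xi|^2+B\big(y,b+\tfrac12|\xi|^2\big).\label{young}
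\end{gather}
The identity is immediate. The inequality restates $\int_A(y+b+\xi\cdot v-\frac12|v|^2)dv\le P(y+b+\frac12|\xi|^2)$.

Given $f$, let $A_s(x)=\{v:f(x,v)>s\}$, $\rho_s=|A_s|$ and $j_s=\int_{A_s}v\,dv$. For a function $h(x)$ and a number $k$, we define
$$D_s(f;h,k)=\int_{\RR^3}d(A_s,y_s+k-h)\,dx,\qquad \Gamma_s(h,k)=\int_{\RR^3}B(y_s,k-h)\,dx,$$
and $D_s(f)=D_s(f;0,0)$. Then $D(f)=\int_0^\infty D_s(f)ds$. If $D(f)<\infty$, all the volumes $\mu_f(s)$ are finite, because $E(s)<\Phi(\infty)$.

Let $\cX$ be the space of bounded, compactly supported $H^1$ functions. For $f\in\cE_Q$ and $h\in\cX$, set
\begin{equation}\label{defF}
\cF(f,h)=D(f)+\int h(\rho_f-\rho_Q)\,dx+\frac12\|\na h\|^2=\cH_Q(f)+\frac12\|\na(h-h_f)\|^2 .
\end{equation}
Integrating \eqref{shift} in $x$ gives, whenever $D_s(f)$ and $\Gamma_s(h,k)$ are finite,
\begin{equation}\label{ident}
D_s(f)+\int h\big(\rho_s-P'(y_s)\big)dx=D_s(f;h,k)-\Gamma_s(h,k)+k\big(\mu_f(s)-\mu_Q(s)\big).
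\end{equation}
The integral in $s$ of the left-hand side is $\cF(f,h)-\frac12\|\na h\|^2$. Thus, if $\mu_f=\mu_Q$,
$$\cF(f,h)\ge\cJ(h):=\frac12\|\na h\|^2-\int_0^\infty\inf_k\Gamma_s(h,k)\,ds .$$
This is a relative version of the reduced functional of \cite{LMR}.

The function $\Gamma_s(h,\cdot)$ is convex, with derivative $\int P'(y_s+k-h)dx-\mu_Q(s)$. The integral increases continuously from $0$ to $+\infty$ as $E(s)+k$ runs over $(-\infty,\Phi(\infty))$, because $\Phi(\infty)-\Phi(r)\gtrsim1/r$ at infinity. If $\mu_Q(s)>0$, the infimum is therefore attained at the unique $k_0(s)$ such that
\begin{equation}\label{k0}
\int_{\RR^3}P'\big(y_s+k_0(s)-h\big)dx=\mu_Q(s).
\end{equation}
If $\mu_Q(s)=0$, the infimum is zero and we set $k_0(s)=-\infty$. Note that $E+k_0$ is nonincreasing in $s$.

\subsection{Estimates on the density and the current}

We use the standard interpolation inequality
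\begin{equation}\label{interp}
\|\rho_g\|_{\dot H^{-1}}\le C\|\rho_g\|_{L^{6/5}}\le C\||v|^2g\|_{L^1}^{1/4}\|g\|_{L^{9/7}}^{3/4},
\end{equation}
and the spaces $X=L^2+L^{5/3}$ and $Y=L^2+L^{5/4}$ on $\RR^3$. We write $j_g=\int vg\,dv$. For $s,\sigma\le1$, let
$$\omega(s)=\big(1+E(s)-E(1)\big)^{3/2},\qquad \Omega(\sigma)=\int_0^\sigma\omega(s)\,ds .$$
Since $\rho_Q(1)$ is finite, $\Omega(\sigma)$ is finite and tends to $0$ with $\sigma$.

\begin{lemma}[Low and high levels]\label{lemlevels}
{\rm(i)} Let $\tilde y_s(x)\le E(s)-E(1)+L+u(x)$ for $s\le1$, where $u\ge0$ and $\|u\|_{L^{5/2}}\le L$. One such choice is $\tilde y_s=y_s$. For $\sigma\le1$, set
$$\tilde D=\int_0^1\!\!\int d(A_s,\tilde y_s)\,dxds,\qquad \varrho=\int_0^\sigma\big(\rho_s-P'(\tilde y_s)\big)ds,\qquad j=\int_0^\sigma j_s\,ds .$$
Then
$$\int\min(\varrho^2,|\varrho|^{5/3})dx\le C_L(1+\tilde D),\qquad \|\varrho\|_X+\|j\|_Y\le C_L(1+\tilde D)\,\Omega(\sigma)^{1/5}.$$

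{\rm(ii)} If $g=(f-\sigma)_+\in L^1\cap L^{9/7}$, then $\int|v|^2g\le C(1+D(f))$, where $C$ depends on $\sigma$ and on $\|g\|_{L^{9/7}}$.

{\rm(iii)} If $\varrho=\dv J$, then $\|\varrho\|_{\dot H^{-1}}\le\delta\|\varrho\|_X+C_\delta\|J\|_Y$ for every $\delta>0$.

{\rm(iv)} Let $g$ be a bounded, weakly continuous solution of the transport equation in \eqref{vp}, with a field in $L^\infty_tL^2_{loc}$ and with $\int(1+|v|^2)|g|$ bounded in time. Then $\pa_t\rho_g+\dv j_g=0$, and $\int g$ is constant.
\end{lemma}

\begin{proof}
(i) By \eqref{young}, \eqref{Bbound} and Young's inequality,
\begin{equation}\label{low}
b\big(\rho_s-P'(\tilde y_s)\big)+\xi\cdot j_s\le d(A_s,\tilde y_s)+C_L\omega(s)\big(u^{5/2}+b^2+|b|^{5/2}+|\xi|^2+|\xi|^5\big).
\end{equation}
Integrate over $s<\sigma$. Optimizing in $b$ gives the first bound. For the second, test with functions $b\in X^*=L^2\cap L^{5/2}$ and $\xi\in Y^*=L^2\cap L^5$ of norm $\Omega(\sigma)^{-1/5}$.

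(ii) We have $\int_A(\frac12|v|^2-y)_+dv\le d(A,y)$. Hence $g_N=g\un_{\{|v|\le N\}}$ satisfies
$$\frac12\int|v|^2g_N\le D(f)+\|(y_\sigma)_+\|_{L^6}\|\rho_{g_N}\|_{L^{6/5}} .$$
Apply \eqref{interp} and let $N\to\infty$.

(iii) Write $h\in\dot H^1$ as $h_1+h_2$, where $h_1$ is a mollification of $h$ at a small scale. Then $\|h_2\|_{X^*}\le\delta\|\na h\|$ and $\|\na h_1\|_{Y^*}\le C_\delta\|\na h\|$.

(iv) Use a cutoff in velocity at scale $N$. The function $\int_{N\le|v|\le2N}|g|dv$ is $O(N^3)$ in $L^\infty$ and $O(N^{-2})$ in $L^1$, so the force term is $O(N^{-1/2})$. The mass is constant because $j_g$ is bounded in $L^1$.
\end{proof}

Along a weak solution, $D(f(t))$ is locally bounded by \eqref{conserv}. If $f$ is bounded, we may apply (iv) to $(f-\sigma)_+$ and let $\sigma\to0$ by means of (i). This gives
\begin{equation}\label{conteq}
\pa_t\rho_f+\dv j_f=0,\qquad j_f\in L^\infty_{loc}([0,\infty),Y).
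\end{equation}

\section{Study of the reduced functional $\cJ$}

\subsection{A nonlinear Antonov inequality}

The next estimate requires no smallness, and its constant is the same for all models.

\begin{proposition}[Radial coercivity]\label{proprad}
Let $h\in\cX$ be radial, with $\Phi+h$ nondecreasing. Then $\cJ(h)\ge\frac1{16}\|\na h\|^2$.
\end{proposition}

\begin{proof}
Let $\ell(r)=rm(r)=r^3\Phi'(r)$, the squared angular momentum of the circular orbit of radius $r$.

\step{Step 1. Transport of one level.} Fix $s$ with $\mu_Q(s)>0$. Let $\varrho_0=P'(y_s)$ and $\varrho=P'(y_s+k_0(s)-h)$. Both are radial, nonincreasing and continuous for $r>0$, and by \eqref{k0} they have the same mass. Let $U(\varrho)=c\varrho^{5/3}$ be the Legendre transform of $P$, so that $U(P'(y))=yP'(y)-P(y)=\frac32P(y)$. Then
\begin{equation}\label{gammaU}
-\Gamma_s(h,k_0)=\int_{\RR^3}\big[U(\varrho)-U(\varrho_0)+(\Phi+h)(\varrho-\varrho_0)\big]dx .
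\end{equation}
All terms are finite, since $\Phi\in L^6_{loc}$.

Define the increasing $\mathcal C^1$ map $T$ on $(0,r_s)$ by $\int_{B_{T(r)}}\varrho=\int_{B_r}\varrho_0=:n(r)$. Put $q=r/T$, and let $J=T^2T'/r^2$ be the Jacobian. The convex function $J^{-2/3}$ lies above its tangent at $J=q^{-3}$. Since $q^5J=q^2-rqq'$, this means
$$J^{-2/3}\ge\frac53q^2-\frac23q^5J=\frac{(r^3q^2)'}{3r^2}.$$
Now $\int U(\varrho)=\frac32\int P(y_s)J^{-2/3}$ and $\pa_rP(y_s)=-\varrho_0\Phi'$. We integrate by parts on compact subintervals of $(0,r_s)$. The outer boundary term is nonnegative. The inner one tends to zero, because $\varrho_0$ is nonincreasing and so, by H\"older's inequality,
$$r^3P(y_s(r))q(r)^2\le C\frac{n(r)^{5/3}}{T(r)^2}\le C\int_{B_{T(r)}}\varrho^{5/3}.$$
We obtain
$$\int U(\varrho)\,dx\ge\int\frac{\ell(r)}{2T(r)^2}\,\varrho_0\,dx,\qquad \int U(\varrho_0)\,dx=\int\frac{\ell(r)}{2r^2}\,\varrho_0\,dx,$$
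the equality being the same computation with $q=1$. Thus \eqref{gammaU} yields
$$\Gamma_s(h,k_0)\le-\int\varrho_0(x)\int_r^{T(r)}\Big(\frac{\ell(\tau)-\ell(r)}{\tau^3}+h'(\tau)\Big)d\tau\,dx\le\int\varrho_0(x)Z(r)\,dx,$$
where, since $\ell$ is increasing, we may take
$$Z(r)=\int_{\{\tau>0:\ (r-\tau)h'(\tau)>0\}}\Big(|h'(\tau)|-\frac{|\ell(\tau)-\ell(r)|}{\tau^3}\Big)_+d\tau .$$

\step{Step 2. Summation over the levels.} The function $Z$ does not depend on $s$. Hence
$$\int_0^\infty\inf_k\Gamma_s(h,k)\,ds\le4\pi\int_0^\infty Z(r)\,dm(r).$$
We exchange the integrals in $r$ and $\tau$. Fix $\tau$, and set $\zeta=m(r)/m(\tau)$ and $b=\tau^2|h'(\tau)|/m(\tau)$. Since $m(r)/r^3$ is nonincreasing,
$$|\ell(\tau)-\ell(r)|\ge\tau m(\tau)|1-\zeta^{4/3}| .$$
According to the sign of $h'(\tau)$, the integral in $r$ is therefore at most $m(\tau)^2/\tau^2$ times one of
$$\int_0^1\big(b-1+\zeta^{4/3}\big)_+d\zeta,\qquad \int_1^\infty\big(b+1-\zeta^{4/3}\big)_+d\zeta .$$
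The second is at most $\frac38b^2$, as $\zeta^{4/3}-1\ge\frac43(\zeta-1)$. The first equals $\max_{0\le a\le1}(ba-\int_0^a\varphi)$, where $\varphi(t)=1-(1-t)^{4/3}$. As $\varphi$ is concave and $\varphi(0)=0$, we have $\int_0^a\varphi\ge a^2\int_0^1\varphi=\frac47a^2$. So both integrals are at most $\frac7{16}b^2$, and
$$\int_0^\infty\inf_k\Gamma_s(h,k)\,ds\le\frac7{16}\,4\pi\int_0^\infty\tau^2h'(\tau)^2d\tau=\frac7{16}\|\na h\|^2 .$$
\end{proof}

\subsection{A global lower bound}

We now remove the radial symmetry and the constraint $\mu_f=\mu_Q$. The defect in this constraint is measured by
\begin{equation}\label{nu}
\nu(f)=\int_0^\infty(1+s^{2/7})|\mu_f-\mu_Q|\,ds\le\int_{\RR^6}|f-Q|+|f^{9/7}-Q^{9/7}| .
\end{equation}
By Lemma \ref{lemQ}, $Q\in L^\infty+L^{9/7}$. Hence $\nu(f)\to0$ when $f-Q\to0$ in $L^1\cap L^{9/7}$.

Let $h\in\mathcal C_c^\infty(B_R)$. We define, in $B_R$,
$$\tilde h=\min\big(h,\Phi(R)-\Phi\big),\qquad u=\Phi(R)-\Phi-\tilde h,\qquad h^\sharp=\Phi(R)-\Phi-u^*,$$
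and extend these functions by zero. Here $u^*$ is the symmetric decreasing rearrangement of $u\ge0$. By the P\'olya-Szeg\H o inequality,
$$\delta(u):=\|\na u\|^2-\|\na u^*\|^2\ge0 .$$
Rearrangement preserves order, so $\|h^\sharp\|_{L^\infty}\le\|\tilde h\|_{L^\infty}$. Thus $h^\sharp$ satisfies the hypotheses of Proposition \ref{proprad}.

\begin{proposition}[Global lower bound]\label{propglob}
Let $f\in\cE_Q$ with $\nu(f)<\infty$, let $h\in\mathcal C_c^\infty(B_R)$ and let $0<\theta\le1$. Set
$$G=\|\na h^\sharp\|,\qquad \Lambda=\theta^{-1}(1+G)^{4/3},\qquad K(s)=\Lambda(1+s^{2/7}).$$
Let $k_0$ be associated with $h^\sharp$ by \eqref{k0}, and let $k(s)$ be the point of $[-K(s),K(s)]$ closest to $k_0(s)$. Then
\begin{multline}\label{glob}
\int_0^\infty D_s(f;\tilde h,k(s))\,ds+\frac12\delta(u)+\frac{G^2}{16}\\
\le\cF(f,h)+\Big(\frac{\nu(f)}\theta+C\theta^{7/2}+C\theta^{5-2\alpha}\Big)(1+G)^{4/3}.
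\end{multline}
\end{proposition}

\begin{proof}
\emph{Step 1. The cost of truncating $k_0$.} Let $b_s=(|h^\sharp|-K(s))_+$. If $k_0<-K$, then
$$\Gamma_s(h^\sharp,k)-\inf\Gamma_s(h^\sharp,\cdot)\le\int\!\!\int_{-\infty}^{-K}\big(P'(y_s+t-h^\sharp)-P'(y_s)\big)_+dt\,dx\le\int B(y_s,b_s)\,dx .$$
If $k_0>K$, the same argument gives the bound $\int B(y_s,-b_s)dx$. A radial function satisfies $|h^\sharp(r)|\le Gr^{-1/2}$, so $b_s$ vanishes for $r\ge\theta^2$. By \eqref{Bbound}, the integral in $s$ of these errors is at most
$$C\int_{r<\theta^2}\rho_Q|h^\sharp|\,dx+C\Lambda^{-7/2}\int|h^\sharp|^6dx\le CG\theta^{5-2\alpha}+C\theta^{7/2}(1+G)^{4/3}.$$
In addition, $\int|k||\mu_f-\mu_Q|ds\le\Lambda\nu(f)$.

\step{Step 2. Symmetrization.} Since $\Delta\Phi=\rho_Q$,
$$\cF(f,h)=D(f)+\int h\rho_f\,dx+\frac12\int_{B_R}\big(|\na(\Phi+h)|^2-|\na\Phi|^2\big)dx .$$
Hence $\cF(f,h)\ge\cF(f,\tilde h)$. The functions $\Phi+\tilde h$ and $\Phi+h^\sharp$ are equimeasurable in $B_R$ and equal outside. Therefore $\Gamma_s(\tilde h,k)-\Gamma_s(h^\sharp,k)=\int P'(y_s)(\tilde h-h^\sharp)dx$. We integrate in $s$ and use $\Delta\Phi=\rho_Q$ again:
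$$\frac12\|\na\tilde h\|^2-\int_0^\infty\Gamma_s(\tilde h,k)\,ds=\frac12\delta(u)+\frac12G^2-\int_0^\infty\Gamma_s(h^\sharp,k)\,ds .$$
It remains to integrate \eqref{ident} for $\tilde h$ and $k(s)$, and to apply Step 1 and Proposition \ref{proprad}.
\end{proof}

\subsection{The spectral gap}

In the rest of this section $Q$ is bounded. Then $\Phi\in\mathcal C^2(\RR^3)$, $\Phi'\simeq r$ near $0$, and $-\Delta\pa_i\Phi=V\pa_i\Phi$. Since $0\le\rho_Q\le3\Phi'/r$, we also have $|\na^2\Phi|\le C\Phi'/r$. In case (A) this gives $\pa_i\Phi\in\dot H^1$, and we let $\cN$ be the span of these three functions. In case (B) we let $\cN=\{0\}$.

For $r_s>0$, set $a_s=\int P''(y_s)dx$ and $\bar h_s=a_s^{-1}\int P''(y_s)h\,dx$. The Hessian of $\cJ$ is
$$\cA(h)=\|\na h\|^2-\int_{\{r_s>0\}}\int P''(y_s)(h-\bar h_s)^2dx\,ds .$$
The double integral is at most $\int Vh^2$. By \eqref{univ} and Hardy's inequality, $\cA$ is therefore continuous on $\dot H^1$.

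\begin{proposition}[Spectral gap]\label{propgap}
Under {\rm(A)} or {\rm(B)} there is $c>0$ such that $\cA(h)\ge c\,\mathrm{dist}_{\dot H^1}(h,\cN)^2$ for all $h\in\dot H^1$.
\end{proposition}

\begin{proof}
By density we may take $h\in\mathcal C_c^\infty(\RR^3\setminus\{0\})$. Write $h=h_0+h_1$, where $h_0$ is the spherical mean. Then $\cA(h)=\cA(h_0)+\cA(h_1)$ and $\cA(h_1)=\int|\na h_1|^2-Vh_1^2$.

For small $\eps>0$, Proposition \ref{proprad} applies to $\eps h_0$. When $r_s>0$, the corresponding $k_0(s)$ is at most $\eps\|h_0\|_{L^\infty}$ in absolute value. Hence $\eps^{-2}\inf_k\Gamma_s(\eps h_0,k)$ tends to $\frac12\min_k\int P''(y_s)(h_0-k)^2$. Fatou's lemma gives $\cA(h_0)\ge\frac18\|\na h_0\|^2$.

Expand $h_1=\sum\Phi'(r)q_{lj}(r)Y_{lj}$ in orthonormal spherical harmonics of degree $l\ge1$. As in \cite{LMR}, we use that $\Phi'>0$ solves the radial equation of degree one. This gives
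$$\cA(h_1)=\sum_{l,j}\int_0^\infty\Phi'^2\Big(r^2(q_{lj}')^2+\big(l(l+1)-2\big)q_{lj}^2\Big)dr .$$
For $l=1$ we need a classical weighted Hardy inequality \cite{Mu}. Suppose that on some interval $W'=\pm\Phi'^2$ and $0\le W\le Cr\Phi'^2$, and that $Wq^2$ vanishes at both ends. Then $\int\Phi'^2q^2\le2\int W|qq'|$, and so $\int\Phi'^2q^2\le4C^2\int r^2\Phi'^2q'^2$. In case (B) we apply this to $q_{1j}$ with $W=\int_0^r\Phi'^2$. In case (A) we apply it to $q_{1j}-q_{1j}(1)$, with $W=\int_0^r\Phi'^2$ on $(0,1)$ and $W=\int_r^\infty\Phi'^2$ on $(1,\infty)$.

In both cases we obtain $\psi\in\cN$ with $\int r^{-2}(h_1-\psi)^2dx\le C\cA(h_1)$. Since $\cA(h_1-\psi)=\cA(h_1)$ and $V\le64r^{-2}$, it follows that $\|\na(h_1-\psi)\|^2\le C\cA(h_1)$.
\end{proof}

\subsection{Coercivity near $Q$}

If $f\le M$, the levels $s\ge M$ contribute nothing to the left-hand side of \eqref{ident}, and we discard them.

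\begin{lemma}[The remainder]\label{lemrem}
Assume {\rm(G)}. Let $h\in\dot H^1$ and $G=\|\na h\|$. For every $\eps>0$,
\begin{equation}\label{rem}
\int_0^M\!\!\int|h|^{5/2}\un_{\{y_s+2|h|>0\}}dx\,ds\le\eps G^2+C_\eps G^6 .
\end{equation}
Moreover, for $0\le f\le M$,
\begin{equation}\label{pair}
\int_0^M\Gamma_s(h,0)\,ds\le C(G^2+G^6),\qquad \int|h||\rho_f-\rho_Q|\,dx\le D(f)+C(G^2+G^6).
\end{equation}
In particular $f\in\cE_Q$ if $D(f)<\infty$, and $\|\na h_f\|^2\le CD(f)$ if $D(f)\le1$.
\end{lemma}

\begin{proof}
For $b>0$, let $\Theta$ be the measure of $\{s<M:E(s)>\Phi(r)-2b\}$. By the Hardy and Sobolev inequalities, \eqref{rem} follows from the bound
\begin{equation}\label{theta}
b^{5/2}\Theta\le C\eps\,r^{-2}b^2+C_\eps b^6\qquad(0<\eps<1/2).
\end{equation}
If $\Phi(r)-2b\le\Phi(1)$, then either $r\le2$ or $2b\ge\Phi(2)-\Phi(1)$. In both cases \eqref{theta} follows from $\Theta\le M$. Otherwise, let $\tau\in(1,r)$ satisfy $\Phi(\tau)=\Phi(r)-2b$. By \eqref{univ},
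$$\Theta\le F(\Phi(\tau))\le C\tau^{-2}w(\tau)^{-1/2}.$$
If $b\le\eps^2w(\tau)$, then $r\le2\tau$ by \eqref{doubling}, and $b^{5/2}\Theta\le C\eps r^{-2}b^2$. If $b>\eps^2w(\tau)$, we use (G) in the form $\tau^{-2}\le Cw(\tau)^4$, and get $\Theta\le Cw(\tau)^{7/2}\le C_\eps b^{7/2}$. This proves \eqref{theta}.

By \eqref{Bbound}, \eqref{univ} and \eqref{rem}, $\int_0^M\!\int B(y_s,\pm|h|)\le C(G^2+G^6)$. Together with \eqref{young}, this gives \eqref{pair}. The last assertions follow by duality, with test functions of size $G=\sqrt{D(f)}$.
\end{proof}

\begin{proposition}[Coercivity near $Q$]\label{proploc}
Under the hypotheses of Theorem \ref{thm2} there are $\delta_0,C>0$ with the following property. Let $f,f_0\in\cE_Q$ be bounded by $M$, with $\mu_f=\mu_{f_0}$. If $h_f$ is orthogonal to $\cN$ in $\dot H^1$ and $\|\na h_f\|\le\delta_0$, then
$$\|\na h_f\|^2\le C\big(\cH_Q(f)_++D(f_0)\big).$$
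\end{proposition}

\begin{proof}
Let $h\in\mathcal C_c^\infty$, $G=\|\na h\|$ and $0<r_0<1$. Set $k(s)=\bar h_s$ if $r_s\ge r_0$, and $k(s)=0$ otherwise. Then $\int a_sk^2ds\le\int Vh^2\le CG^2$.

\step{Step 1. Taylor expansion.} Let $r=r_s\ge r_0$ and $w=w(r)$. By \eqref{doubling},
$$a_s\ge cr^3w^{1/2},\qquad \|P''(y_s)\|_{L^{6/5}}\le Cr^{5/2}w^{1/2}.$$
Hence $|k|\le CGr^{-1/2}\le C_{r_0}Gw$, by (G). For small $G$, \eqref{doubling} shows that $\{y_s+2|k|>0\}\subset B_{2r}$. Thus
\begin{equation}\label{remk}
\int|k|^{5/2}\un_{\{y_s+2|k|>0\}}dx\le C_{r_0}G^{1/2}a_sk^2 .
\end{equation}
For $r_s<r_0$ we have $\int P''(y_s)h^2\le Cr_0^2G^2$. Finally, by \eqref{Bbound},
$$B(y_s,k-h)\le\tfrac12P''(y_s)(h-k)^2+C|h|^{5/2}\un_{\{y_s+2|h|>0\}}+C|k|^{5/2}\un_{\{y_s+2|k|>0\}} .$$
Given $\eps>0$, we choose $r_0$ small and then $G$ small. Using \eqref{rem} and \eqref{remk}, we find
$$\frac12G^2-\int_0^M\Gamma_s(h,k(s))\,ds\ge\frac12\cA(h)-\eps G^2 .$$

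\step{Step 2. The defect in the volumes.} Apply \eqref{ident} to $f_0$, with $(h,k)$ replaced by $(0,\pm\eps k)$. For small $G$, \eqref{Bbound} and \eqref{remk} give $\Gamma_s(0,\pm\eps k)\le C\eps^2a_sk^2$. Hence
$$\int_0^M|k||\mu_f-\mu_Q|\,ds\le\eps^{-1}D(f_0)+C\eps G^2 .$$
Now \eqref{ident} for $f$ yields $\cF(f,h)\ge\frac12\cA(h)-C\eps G^2-\eps^{-1}D(f_0)$. Let $h\to h_f$ in $\dot H^1$, and use \eqref{defF} and Proposition \ref{propgap} with $\eps$ small.
\end{proof}

\section{Compactness of minimizing sequences}

We use the following case of a theorem of Burchard and Guo \cite[Theorem 2]{BG}. \emph{Let $u\in\dot H^1(\RR^3)$ be symmetric decreasing, with a distribution function which is absolutely continuous on compact subsets of $(0,\infty)$. Let $u_n\ge0$ in $\dot H^1$ satisfy $u_n^*\to u$ in $\dot H^1$ and $\|\na u_n\|\to\|\na u\|$. Then $u_n(\cdot+z_n)\to u$ in $\dot H^1$ for suitable $z_n\in\RR^3$.}

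\begin{proposition}[Compactness above each level]\label{propcomp}
Let $Q$ be any nonincreasing spherical model, and let $0<\sigma<\|Q\|_{L^\infty}$. Let $f_n\in\cE_Q$ satisfy $\nu(f_n)\to0$ and $\limsup\cH_Q(f_n)\le0$. Then, along a subsequence and for suitable $z_n$,
$$\int_{\RR^6}(1+|v|^2)\big|(f_n^{z_n}-\sigma)_+-(Q-\sigma)_+\big|\,dxdv\to0 .$$
\end{proposition}

\begin{proof}
\emph{Step 1. The potential.} Choose $R_n\ge n$ and $h_n\in\mathcal C_c^\infty(B_{R_n})$ with $\|\na(h_n-h_{f_n})\|\to0$. Choose $\theta_n\to0$ with $\nu(f_n)/\theta_n\to0$. By \eqref{defF}, the three terms on the left of \eqref{glob} tend to zero.

Let $\lambda=E(\sigma)$, $\phi_n=\Phi+\tilde h_n$ and $u_n=(\lambda-\phi_n)_+$. For large $n$, $u_n$ has the form $(u-c)_+$, where $c>0$ and $u$ is the function in \eqref{glob}. Since $\delta(u)=\delta((u-c)_+)+\delta(\min(u,c))$, we get $\delta(u_n)\to0$. The functions $u_n^*=(\lambda-\Phi-h_n^\sharp)_+$ are supported in a fixed ball, because $\lambda<\Phi(\infty)$ and $|h_n^\sharp|\le\|\na h_n^\sharp\|r^{-1/2}$. They therefore converge to $(\lambda-\Phi)_+$ in $H^1$. As $\Phi'>0$, the theorem of Burchard and Guo applies. We translate $f_n$, $\phi_n$ and $u_n$ by the resulting $z_n$ and keep the notation. Along a subsequence, $\phi_n\to\Phi$ almost everywhere on $\{\Phi<\lambda\}$.

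\step{Step 2. Convergence in $L^1\cap L^{9/7}$.} If $\mu_Q(s)>0$, then \eqref{k0} and $h_n^\sharp\to0$ give $k_{0,n}(s)\to0$, hence $k_n(s)\to0$. Let $S_n(s)=\{e<E(s),\ f_n\le s\}$. The first term of \eqref{glob} bounds
$$\int_\sigma^\infty\!\!\int_{S_n(s)}\Big(E(s)+k_n(s)-\frac{|v|^2}2-\phi_n\Big)_+dxdv\,ds .$$
The set $\{(s,x,v):s>\sigma,\ e<E(s)\}$ has finite measure. On it the integrand converges almost everywhere to the positive function $E(s)-e$. Hence $\int_\sigma^\infty|S_n(s)|ds\to0$. Since $\nu(f_n)\to0$, it follows that $(f_n-\sigma)_+\to(Q-\sigma)_+$ in $L^1$. The $L^{9/7}$ norms converge as well, again because $\nu(f_n)\to0$. So the convergence also holds in $L^{9/7}$.

\step{Step 3. The kinetic energy.} Let $g_n=(f_n-\sigma)_+-(Q-\sigma)_+$. By Lemma \ref{lemlevels}(ii), both terms have finite kinetic energy. Dominated convergence gives $\int|v|^2(g_n)_-\to0$. For $s\ge\sigma$, the monotonicity of $E$ and of $E+k_{0,n}$ gives $E(s)+k_n(s)\le\lambda+|k_{0,n}(\sigma)|$. Thus
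$$\frac{|v|^2}2\le\Big(\frac{|v|^2}2+\phi_n-E(s)-k_n(s)\Big)_++|k_{0,n}(\sigma)|+u_n .$$
We integrate over $\{s>\sigma,\ Q\le s<f_n\}$, and use \eqref{glob} and \eqref{interp}:
$$\frac12\int|v|^2(g_n)_+\le o(1)+C\|u_n\|_{L^6}\Big(\int|v|^2(g_n)_+\Big)^{1/4}\|g_n\|_{L^{9/7}}^{3/4}.$$
Hence $\int|v|^2(g_n)_+\to0$.
\end{proof}

\section{Nonlinear stability of $Q$}

The existence statements of both theorems are contained in Proposition \ref{propex}. Here we prove the estimates.

\subsection{Proof of Theorem \ref{thm1}}

We may assume that $\eps<\|Q\|_{L^\infty}$. If the theorem fails, there are solutions satisfying \eqref{hyp1} with $\eta=1/n$, and times $t_n$ at which \eqref{concl1} fails for every shift. Let $f_n$ be their values at these times. By \eqref{conserv} and \eqref{nu}, Proposition \ref{propcomp} applies to $f_n$ with $\sigma=\eps$. Since
$$\big(|f-Q|-\eps\big)_+\le\big|(f-\eps)_+-(Q-\eps)_+\big|,$$
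this is a contradiction.\qed

\subsection{Proof of Theorem \ref{thm2}}\label{secthm2}

Let $\eta>0$ be any sufficiently small number such that $D(f_0)\le\eta$ and $\cH_Q(f(t))\le\eta$ on the time interval considered. We prove the estimates with $\eta$ in place of $D(f_0)$, which suffices by \eqref{conserv}. Besides these two bounds, we use only $\mu_{f(t)}=\mu_{f_0}$, the continuity of $h_f$, and \eqref{conteq}.

By Lemma \ref{lemrem}, $\|\na h_{f_0}\|^2\le C\eta$. In case (B), Proposition \ref{proploc} and continuity give $\|\na h_{f(t)}\|^2\le C\eta$ for all $t$. Then $D(f)=\cH_Q(f)+\frac12\|\na h_f\|^2\le C\eta$, as required. From now on we assume (A).

\step{Step 1. Translation invariance.} Since $\pa_i\Phi\in\dot H^1$, the map $z\mapsto g_z=\Phi(\cdot-z)-\Phi$ is $\mathcal C^1$ with values in $\dot H^1$. Let $f\in\cE_Q$ with $f\le M$. We integrate \eqref{shift} with $b=-g_z$, first in $s$ and then in $x$. This is justified by \eqref{pair}, and it gives
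$$D(f^z)=D(f)-\int\na g_z\cdot\na h_f\,dx+\int_0^M\Gamma_s(g_z,0)\,ds,\qquad h_{f^z}=(h_f-g_z)(\cdot+z).$$
Therefore $f^z\in\cE_Q$, and
$$\cH_Q(f^z)-\cH_Q(f)=\int_0^M\Gamma_s(g_z,0)\,ds-\frac12\|\na g_z\|^2 .$$
The right-hand side does not depend on $f$, so it is additive in $z$. It is also even in $z$. Hence it vanishes, and $\cH_Q(f^z)=\cH_Q(f)$.

\step{Step 2. Modulation.} Condition (A) implies $\Phi'(r)\to0$, and (G) implies $\na\Phi\notin L^2$. By Fatou's lemma, $\|\na g_z\|\to\infty$ as $|z|\to\infty$. So the continuous function
$$\Delta(t)=\inf_z\|\na(h_{f(t)}-g_z)\|$$
is attained at some $z(t)$, and the potential $h_{f^{z(t)}(t)}$ is orthogonal to $\cN$. By Step 1 and Proposition \ref{proploc}, $\Delta(t)\le\delta_0$ implies $\Delta(t)^2\le C\eta$. Since $\Delta(0)^2\le C\eta$, this bound holds for all $t$. Then $D(f^{z(t)}(t))=\cH_Q(f(t))+\frac12\Delta(t)^2\le C\eta$, which is \eqref{concl2}.

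\step{Step 3. The drift.} Let $\zeta\ge0$ be a radial function in $\mathcal C_c^\infty$ which equals $1$ on $B_2$, and let $\zeta_R=R^{-3}\zeta(\cdot/R)$. The radial function $\Psi=\zeta_R*\Phi$ has Laplacian $\zeta_R*\rho_Q\ge cm(R)R^{-3}$ on $B_R$. Moreover $\int\zeta_R\na g_z=\na\Psi(-z)$. Set $I(t)=\int\zeta_R\na h_{f(t)}dx$. If $|z(t)|\le R$, then
\begin{equation}\label{zI}
c\,m(R)R^{-3}|z(t)|\le|\na\Psi(-z(t))|\le|I(t)|+C\sqrt\eta\,R^{-3/2}.
\end{equation}
Also $|I(0)|\le C\sqrt\eta\,R^{-3/2}$.

We have $I=-\int\na N\,(\rho_f-\rho_Q)dx$, where $N$ is the Newtonian potential of $\zeta_R$, and $|\na^2N|\le C(R+r)^{-3}$. So \eqref{conteq} gives, as long as $|z|\le R$,
$$|I'|\le C\int(R+r)^{-3}|j_{f^z}|\,dx .$$
Let $\psi=(\eta/m(R))^{1/2}R^3(R+r)^{-3}$. Since $\rho_Q\le3m(R)R^{-3}$ outside $B_R$, we have $\int\rho_Q\psi^2\le C\eta$. By (G), $\|\na(\psi^2)\|^2=C\eta^2R/m(R)^2\le C\eta^2$. Now \eqref{young} with $b=0$ and $|\xi|=\psi$, together with \eqref{pair}, yields $\int\psi|j_{f^z}|\le C\eta$. Thus $|I'|\le C\sqrt{\eta\,m(R)}\,R^{-3}$. By \eqref{zI} and (G), if $t\le t_R$ and $|z|\le R$ on $[0,t]$, then
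$$|z(t)|\le C\sqrt\eta\,R^{3/2}/m(R)\le R/2 .$$

It remains to remove the assumption $|z|\le R$. The continuous function $\|\na g_z\|$ vanishes only at $0$ and tends to infinity at infinity. We have $\|\na g_{z(0)}\|\le C\sqrt\eta$. By uniform continuity of $h_f$ on $[0,t_R]$, there is $\tau>0$ such that $\|\na g_{z(t)-z(t')}\|\le C\sqrt\eta$ for $|t-t'|\le\tau$. For small $\eta$ this gives $|z(0)|\le\frac12$ and $|z(t)-z(t')|\le\frac12$. Induction over intervals of length $\tau$ proves \eqref{drift}.\qed

\subsection{Proof of Proposition \ref{propfail}}

For this model and $r\ge1$,
$$1+\Phi\simeq r^{1/2},\quad \Phi'\simeq r^{-1/2},\quad \rho_Q\simeq r^{-3/2},\quad V=\int|F'|dv\simeq r^{-2},\quad \int|F'||v|^4dv\simeq r^{-1}.$$
In particular (G) holds and Lemma \ref{lemrem} applies. Suppose that \eqref{concl2} holds.

\step{Step 1. The shift vanishes.} If $D(f)$ and $D(f^z)$ are finite, \eqref{pair} shows that $\int|h||\rho_Q(\cdot-z)-\rho_Q|$ is finite for all $h\in\dot H^1$. Now $|\rho_Q'|=V\Phi'\simeq r^{-5/2}$. If $z\ne0$, the integral therefore diverges for $h=(2+r)^{-1/2}/\log(2+r)$. So $z(t)=0$.

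\step{Step 2. The linearized flow is bounded.} Let $H=L^2(|F'(e)|dxdv)$. For $g\in H$, let $h[g]\in\dot H^1$ solve $\Delta h[g]=\int|F'|g\,dv$. This map is bounded by \eqref{univ}. Also $\|v\cdot\na h\|_H^2=\int\rho_Q|\na h|^2$. The operator $\mathcal T=v\cdot\na_x-\na\Phi\cdot\na_v$ generates a unitary group on $H$. By Duhamel's formula, the equation
\begin{equation}\label{lin}
\pa_tg+\mathcal Tg+v\cdot\na h[g]=0
\end{equation}
has a unique distributional solution $S(t)g_0$ in $L^\infty_{loc}([0,\infty),H)$ with datum $g_0\in H$.

Let $g_0\in\mathcal C_c^\infty$, and let $f$ be a weak solution with datum $f_0=Q+\eps|F'|g_0$. For small $\eps$ we have $D(f_0)\le\eps^2\|g_0\|_H^2$. Hence $D(f(t))+\|\na h_{f(t)}\|^2\le C\eps^2\|g_0\|_H^2$. Since $|F'(e+\tau)|\simeq|F'(e)|$ for $e\ge0$ and $|\tau|\le\frac12$,
$$\int_Q^f(e-E(s))\,ds\ge c\min\Big(\frac{(f-Q)^2}{|F'(e)|},\,|f-Q|\Big).$$
Thus $(f-Q)/\eps=|F'|g_\eps+O_{L^1}(\eps)$, with $\|g_\eps(t)\|_H\le C\|g_0\|_H$. Let $g$ be a weak limit of $g_\eps$ as $\eps\to0$. Then $h_f/\eps$ converges weakly to $h[g]$. The quadratic term $(f-Q)\na h_f/\eps$ tends to zero in $L^1_{loc}$, because $f-Q\to0$ in $L^2_{loc}$. So $g$ solves \eqref{lin}. By density, $\sup_{t\ge0}\|S(t)\|_{H\to H}<\infty$.

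\step{Step 3. A localized boost.} Let $\chi(x)$ be a radial cutoff at scale $R\gg1$, equal to $1$ on $B_R$ and supported in $B_{2R}$. Let $g=\chi\,(v_1+t\,\pa_1\Phi)$. The left-hand side of \eqref{lin} equals
$$v_1\,v\cdot\na\chi+t\,v\cdot\na\psi,\qquad \psi=\chi\pa_1\Phi+h[\chi\pa_1\Phi].$$
The first term is $O(1)$ in $H$. Next, $\Delta\psi=2\na\chi\cdot\na\pa_1\Phi+\Delta\chi\,\pa_1\Phi$ is $O(R^{-5/2})$ and is supported in $B_{2R}$. Hence $|\na\psi|\le CR^{1/2}(R+r)^{-2}$ and $\|v\cdot\na\psi\|_H\le CR^{-3/4}$. Finally $\|g(0)\|_H\le CR^{3/4}$. At time $t=R^{3/4}$, Duhamel's formula and Step 2 give $\|g(t)\|_H\le CR^{3/4}$. But
$$\|g(t)\|_H^2\ge t^2\int_{B_R}V(\pa_1\Phi)^2dx\ge cR^{3/2}\log R .$$
This is a contradiction for large $R$.\qed

\appendix
\section{Existence of weak solutions}

\begin{proposition}[Global existence]\label{propex}
Let $f_0\in\cE_Q$. Assume either that $\nu(f_0)<\infty$, or that the hypotheses of Theorem \ref{thm2} hold. Then there is a weak solution with datum $f_0$.
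\end{proposition}

\begin{proof}
In both cases $(f_0-\sigma)_+\in L^1\cap L^{9/7}$ for all $\sigma>0$. Constants may now depend on $f_0$.

\step{Step 1. A scheme which controls the energy.} We build $f^n$ from $f^n(0)=f_0$ by freezing the field on each interval $[t_i,t_{i+1})$, where $t_i=i/n$. Given $f^n(t_i)\in\cE_Q$, choose $h_i\in\mathcal C_c^\infty(\RR^3\setminus\{0\})$ with $\|\na(h_i-h_{f^n(t_i)})\|\le1/n$. Transport $f^n(t_i)$ by the Hamiltonian flow of $e+h_i$. The field is central near $x=0$, so only a null set of trajectories reaches the origin. Outside this set the flow is global, and it preserves Lebesgue measure and $e+h_i$.

It follows that $\mu_{f^n}=\mu_{f_0}$, and that $\pa_t\rho_s+\dv j_s=0$ for almost every $s$. The quantity $D_s(f^n)+\int h_i(\rho_s-P'(y_s))$ is constant on the interval, since it differs by a constant from $\int_{\{f^n>s\}}(e+h_i-E(s))$. For $s\le1$, its second term is at most $\frac12D_s(f^n)+C(h_i)\omega(s)$ in absolute value, by \eqref{low}. For $s>1$ it is at most $\|h_i\|_{L^\infty}(\mu_{f_0}+\mu_Q)$. Hence $D(f^n)$ is bounded on the interval, and $\cF(f^n,h_i)$ is constant.

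We apply Lemma \ref{lemlevels}(i), (iii) to the levels $s<1$, and (ii) with \eqref{interp} to the levels $s>1$. This shows that $\rho_{f^n(t)}-\rho_{f^n(t_i)}\in\dot H^{-1}$. So $f^n(t)\in\cE_Q$, and the construction continues. Write $h^n(t)=h_i$ on $[t_i,t_{i+1})$. By \eqref{defF},
\begin{equation}\label{scheme}
\cH_Q(f^n(t))\le\cF(f^n(t),h^n(t))\le\cH_Q(f_0)+\frac{1+t}n .
\end{equation}

\step{Step 2. Compactness of the fields.} We claim that, if $D(f^n(t))$ is bounded on $[0,T]$, the maps $t\mapsto h_{f^n(t)}$ are equicontinuous with values in a compact subset of $\dot H^1$. Split $\rho_{f^n(t)}-\rho_{f_0}$ into the contributions of the levels $s<\sigma$, $\sigma<s<1/\sigma$ and $s>1/\sigma$.

As $\sigma\to0$, the first is uniformly small in $\dot H^{-1}$, by the continuity equation and Lemma \ref{lemlevels}(i), (iii). So is the third, by (ii) and \eqref{interp}, since $\|(f_0-1/\sigma)_+\|_{L^{9/7}}\to0$. The middle levels form a bounded function with bounded mass and kinetic energy. Its density is bounded in $L^1\cap L^{5/3}$ and its current in $L^1\cap L^{5/4}$. By the continuity equation, the density is tight, and by (iii) it is equicontinuous in $\dot H^{-1}$. By Rellich's theorem it is precompact in $\dot H^{-1}$. This proves the claim. Applied to a single $n$, it shows that $h_{f^n}$ is continuous.

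\step{Step 3. A uniform bound on $D$.} Fix $T$ and let $n$ be large. Under the hypotheses of Theorem \ref{thm2}, the argument of Section \ref{secthm2} applies to $f^n$ on $[0,T]$. Since $\rho_Q$ vanishes at infinity, $t_R\to\infty$ as $R\to\infty$. The shifts are therefore bounded on $[0,T]$, and so are $\|\na h_{f^n}\|$ and $D(f^n)$.

Now suppose that $\nu(f_0)<\infty$. Apply Proposition \ref{propglob} to $f^n(t)$ and $h^n(t)$ with $\theta=1$. By \eqref{scheme}, the left-hand side of \eqref{glob} is bounded. So $\tilde y_s=y_s+k(s)-\tilde h$ satisfies the hypothesis of Lemma \ref{lemlevels}(i), with $L$ and $\tilde D$ bounded. Here we take $u=(y_1-\tilde h)_+$, which is equimeasurable with $(y_1-h^\sharp)_+\le(y_1+Gr^{-1/2})_+$. It follows that $\int_0^1j_s\,ds$ is bounded in $Y$. Moreover $\int_0^1P'(\tilde y_s)ds\le C(1+u^{3/2})$, and similarly for $y_s$. Hence
$$\varrho=\int_0^1\big(\rho_s-P'(y_s)\big)ds$$
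is bounded in $X+L^\infty$. Thus $\varrho\un_{\{|\varrho|>C_1\}}$ is bounded in $X$ for a suitable constant $C_1$. Write $D=D(f^n(t))$. Lemma \ref{lemlevels}(i) for $y_s$ bounds the rest of $\varrho$ in $L^2$ by $C(1+D)^{1/2}$. We now use (iii) for the levels $s<1$, and (ii) with \eqref{interp} for the others:
$$\|\na h_{f^n(t)}\|\le C\delta(1+D)^{1/2}+C_\delta(1+t)+C(1+D)^{1/4}.$$
By \eqref{scheme}, $D\le C+\frac12\|\na h_{f^n(t)}\|^2$. Taking $\delta$ small gives $D\le C(1+t^2)$.

\step{Step 4. Passage to the limit.} Along a subsequence, $h_{f^n}$ and $h^n$ converge in $\dot H^1$, locally uniformly in time, to the same continuous limit $h$. Since $\Delta h$ is locally bounded in time with values in $X+L^{6/5}$, the field $\na(\Phi+h)$ belongs to $L^\infty_{loc}(W^{1,6/5}_{loc})$. We use the renormalization theorem of DiPerna and Lions \cite{DL}: \emph{if a bounded function solves a transport equation with a divergence free field in $L^1_{loc}(W^{1,1}_{loc})$, then so does its square.} It applies up to the ends of any time interval, as one sees by extending the solution by constants and the field by zero.

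Let $\beta\in\mathcal B$. Along a further subsequence, $\beta(f^n(t))$ and $\beta(f^n(t))^2$ converge weakly, for every $t$, to solutions $g_1$ and $g_2$ of the limit equation. Then $g_2-g_1^2$ is a nonnegative solution with zero datum. Its mass and kinetic energy are locally bounded in time, so it vanishes by Lemma \ref{lemlevels}(iv). Hence $\beta(f^n(t))$ converges in $L^2_{loc}$. Taking $\beta(s)=\min((s-\sigma)_+,1/\sigma)$ for a sequence $\sigma\to0$, we obtain $f^n(t)\to f(t)$ in $L^1_{loc}$ for every $t$.

Each $\beta(f)$ solves the limit equation and has constant integral by (iv), so $\mu_{f(t)}=\mu_{f_0}$. Fatou's lemma gives $D(f(t))\le\liminf D(f^n(t))$. By Lemma \ref{lemlevels}(i), (ii), $\rho_{f^n(t)}\to\rho_{f(t)}$ in the sense of distributions, so $h=h_f$. The energy inequality now follows from \eqref{scheme} and the strong convergence of the fields.
\end{proof}

\end{document}
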